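\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title[The metric fundamental class without geometric assumptions]{The metric fundamental class without geometric assumptions}
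\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact metric $n$-manifold with finite Hausdorff $n$-measure has a unique metric fundamental class modulo $2$. No condition on the metric or on the boundary is needed. With integer coefficients we characterize existence, and we show that it can fail in every dimension $n\geq 3$: there is a topological $n$-sphere in $\R^{n+2}$ of finite measure that supports no non-zero integral $n$-cycle. As an application, we prove Lipschitz-volume rigidity for arbitrary closed metric manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Basso, Marti and Wenger \cite{BMW} discovered that the fundamental class of a manifold can often be realized by a current in the sense of Ambrosio--Kirchheim \cite{AK}, even if the metric is far from smooth. Their result is conveniently expressed through the following notion; see \cite{MS,Marti}.

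\begin{definition}\label{def:mfc}
Let $X$ be a metric space with $\Ha^n(X)<\infty$ that is homeomorphic to a closed, oriented Riemannian $n$-manifold $M$. An integral cycle $T\in\bI_n(X)$ is a metric fundamental class if $\varphi_\#T=\deg(\varphi)\cdot\bb{M}$ for all Lipschitz maps $\varphi\colon X\to M$ and $\norm{T}\leq C\Ha^n$ for some $C>0$.
\end{definition}

Such a class exists if $X$ is linearly locally contractible or if $n=2$ \cite{BMW}. Whether any assumption is needed for $n\geq3$ was left open; see \cite[Section 1.1]{MS}. For spaces of finite Nagata dimension, Marti and Soultanis \cite{MS} proved that existence is equivalent to a bound on the local degrees of Lipschitz maps. Cavallucci, Marti, Mondino and Perales \cite{CMMP} recently constructed orientation currents on manifolds in which porous sets are negligible and these local degrees equal $\pm1$.

For non-orientable manifolds, Marti \cite{Marti} introduced the metric fundamental class modulo $2$. He proved its existence when $\Ha^n(\partial X)=0$ and, in addition, $X$ is almost everywhere linearly locally contractible, or has finite Nagata dimension, or is a surface \cite[Theorems 1.4, 1.6 and 1.7]{Marti}.

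\medskip

In this article we settle the existence problem in both settings. Modulo $2$, all of the above assumptions can be dropped. Over the integers, they cannot.

\subsection{Statement of main results}
Throughout, $n\geq2$, and a \emph{metric $n$-manifold} is a metric space homeomorphic to a compact, connected topological $n$-manifold, possibly with boundary. We write $\Z_p=\Z/p\Z$ for $p\in\{0,2,3,\dots\}$, so that $\Z_0=\Z$. Cycles modulo $p$ relative to a closed set $A$ are defined in Section \ref{sec:flat}. They include all $S\in\bI_n(X)$ with $\spt_p(\partial S)\subset A$, and for $A=\emptyset$ they are exactly the integer rectifiable currents $S\in\cI_n(X)$ with $\partial S=0\bmod p$.

As in the proofs in \cite[Section 6]{Marti}, the flat norm modulo $p$ is computed in $l^\infty$ or, equivalently, in the injective hull of $X$. Proposition \ref{prop:intrinsic} shows that this convention is unavoidable, even for subsets of Euclidean space.

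\begin{theorem}\label{thm:modp}
Let $X$ be a metric $n$-manifold with finite Hausdorff $n$-measure. Let $p=2$, or let $X$ be oriented and $p\geq2$. Then there exists $T\in\cI_n(X)$ with $\spt T=X$ and $\norm{T}(\partial X)=0$ such that:
\begin{enumerate}
\item $T$ is a cycle modulo $p$ relative to $\partial X$;
\item $\varphi_\#T=\deg(\varphi,\Z_p)\cdot\bb{M}\bmod p$ for every Lipschitz map $\varphi\colon(X,\partial X)\to(M,\partial M)$ into a compact, connected Riemannian $n$-manifold, oriented if $p\neq2$;
\item if $S\in\cI_n(X)$ is a cycle modulo $p$ relative to $\partial X$, then there is $k\in\Z$ with $S\on(X\setminus\partial X)=k\cdot T\bmod p$;
\item $\norm{T}_p=\norm{T}\leq\lfloor p/2\rfloor\,2^n\omega_n^{-1}\,\Ha^n$.
\end{enumerate}
\end{theorem}

Here, $\omega_n$ is the volume of the Euclidean unit ball. For $p=2$ the constant in (4) is optimal, since equality holds when $X$ is locally isometric to $\R^n$ with the maximum norm. The lower mass bound that \cite{Marti} obtains from linear local contractibility is false in general, because $X$ need not be rectifiable.

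\medskip

We turn to integer coefficients. We show that an oriented metric $n$-manifold $X$ of finite measure carries a measurable \emph{index function} $\theta_X\colon X\to\{0,1,2,\dots\}$. It vanishes on $\partial X$ and on the purely unrectifiable part of $X$. It is determined almost everywhere by the following property: if a Lipschitz map $f\colon X\to\R^n$ is bi-Lipschitz on a Borel set $B\subset X\setminus\partial X$, then $|\deg(f,x)|=\theta_X(x)$ for almost all $x\in B$.

\begin{theorem}\label{thm:integral}
Let $X$ be an oriented metric $n$-manifold with finite Hausdorff $n$-measure. If $\theta_X$ is integrable, then there exists $T\in\cI_n(X)$ that satisfies (1)--(3) of Theorem \ref{thm:modp} with $p=0$ and
$$n^{-n/2}\,\theta_X\Ha^n\leq\norm{T}\leq2^n\omega_n^{-1}\,\theta_X\Ha^n.$$
Otherwise, every cycle $S\in\cI_n(X)$ relative to $\partial X$ vanishes on $X\setminus\partial X$. In particular, a space $X$ as in Definition \ref{def:mfc} supports a non-zero integral $n$-cycle if and only if $\theta_X\in L^1$, and it has a metric fundamental class if and only if $\theta_X\in L^\infty$.
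\end{theorem}

The last equivalence removes the assumption on the Nagata dimension from the equivalence of (1) and (2) in \cite[Theorem 1.2]{MS}. The next result shows that both integrability conditions can fail.

\begin{theorem}\label{thm:example}
Let $n\geq3$ and $N\geq n+2$, and let $M\subset\R^N$ be a closed, connected, orientable smooth $n$-manifold. There exist $n$-rectifiable sets $X_1,X_2\subset\R^N$ with finite Hausdorff $n$-measure, both homeomorphic to $M$, such that:
\begin{enumerate}
\item $X_1$ supports no non-zero integral $n$-cycle;
\item $X_2$ supports a non-zero integral $n$-cycle, but has no metric fundamental class.
\end{enumerate}
The same is true when $X_1$ and $X_2$ are equipped with the induced geodesic metrics.
\end{theorem}

The bound on $n$ is sharp by \cite[Theorem 1.3]{BMW}, and so is the bound on $N$. Indeed, a closed $n$-manifold $X\subset\R^{n+1}$ of finite measure bounds a set of finite perimeter. This gives a non-zero cycle of multiplicity one, and hence $\theta_X\leq1$.

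\medskip

Theorems \ref{thm:modp} and \ref{thm:integral} are special cases of a statement that does not involve manifolds. Let $\mathcal Z_n(X,A;p)$ be the group of cycles $S\in\cI_n(X)$ modulo $p$ relative to $A$ with $\norm{S}(A)=0$, where two currents are identified if their difference lies in $p\,\cI_n(X)$. We denote \v Cech homology by $\check H_*$.

\begin{theorem}\label{thm:cech}
Let $X$ be a compact metric space with finite Hausdorff $n$-measure and let $A\subset X$ be closed. There is a canonical injective homomorphism
$$\mathcal Z_n(X,A;p)\to\check H_n(X,A;\Z_p).$$
It is an isomorphism if $p\geq2$. If $p=0$, its image consists of the classes with integrable multiplicity.
\end{theorem}

The multiplicity of a class is defined in Section \ref{sec:degree}. For comparisons between \v Cech homology and chains in the context of the Euclidean Plateau problem, see \cite{FFL}. We finish with an application.

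\begin{theorem}\label{thm:rigidity}
Let $X$ be a closed metric $n$-manifold and let $M$ be a closed Riemannian $n$-manifold with $\Ha^n(X)=\Ha^n(M)$. Then every surjective $1$-Lipschitz map $f\colon X\to M$ is an isometry.
\end{theorem}

This was known for surfaces \cite{MN,BMW} and, using \cite{Zust}, for orientable manifolds when $X$ is linearly locally contractible \cite{BMW}. Marti \cite{MartiLV} proved it for maps of non-zero degree between oriented manifolds when porous sets in $X$ are negligible, and asked whether the porosity condition is needed.

\subsection{Structure of the article}
Sections \ref{sec:prelim} and \ref{sec:currents} contain background on the degree and on currents.

Section \ref{sec:degree} is the core of the article. Like \cite{BMW,MS,CMMP}, we use local degrees as multiplicities, an idea that in Euclidean space goes back to Federer \cite{FedArea}. The new point is that the local degree of a Lipschitz map along a compact set depends, almost everywhere, only on the restriction of the map to that set. This was previously shown under a porosity assumption \cite{MartiLV}. We also prove that the local degree vanishes on the unrectifiable part. For this we adapt the $BV$ slicing argument of Ambrosio--Kirchheim \cite[Section 7]{AK}, see also \cite{White}, which replaces the perturbation theorem of Bate \cite{Bate} used in earlier work.

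We prove Theorem \ref{thm:cech} in Section \ref{sec:homology} and deduce the results on manifolds in Section \ref{sec:manifolds}. The examples are constructed in Section \ref{sec:examples}. They are built from coverings of the sphere that branch over a codimension two sphere of almost full measure.

\section{Preliminaries}\label{sec:prelim}

\subsection{Metric notions}
In Sections \ref{sec:prelim}--\ref{sec:homology}, $X\subset l^\infty$ is a compact metric space with $\Ha^n(X)<\infty$, the set $A\subset X$ is closed, and $\Omega=X\setminus A$. We write $B(x,r)$ and $N_r(K)$ for open balls and open neighborhoods. Lipschitz maps into $\R^m$ or $l^\infty$ are extended by McShane's theorem whenever necessary.

Eilenberg's inequality \cite[2.10.25]{Federer} states that
\begin{equation}\label{eq:eilenberg}
\int^*_{\R^k}\Ha^{n-k}(B\cap f^{-1}(y))\,dy\leq C\Lip(f)^k\,\Ha^n(B)
\end{equation}
for $B\subset X$, $k\leq n$ and Lipschitz maps $f\colon X\to\R^k$. In particular, almost every fiber of a Lipschitz map $X\to\R^n$ is finite.

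By \cite{Kirchheim}, there are countably many compact sets $K_i\subset\R^n$ and bi-Lipschitz maps $\varphi_i\colon K_i\to\Omega$ whose images $E_i=\varphi_i(K_i)$ are pairwise disjoint and cover every $n$-rectifiable subset of $\Omega$ up to a null set. We fix these maps, as well as Lipschitz extensions $\xi_i\colon X\to\R^n$ of $\varphi_i^{-1}$.

\subsection{Homology and degree}
Fix a point $*\in\Sp^n$. We call a map $X\to\Sp^n$, or a homotopy of such maps, \emph{admissible} if it is Lipschitz and equals $*$ on a neighborhood of $A$. By approximation, every homotopy class of maps $(X,A)\to(\Sp^n,*)$ contains an admissible map, and any two admissible maps in the same class are joined by an admissible homotopy. If $F_1,F_2$ are admissible and the sets $\{F_j\neq*\}$ are disjoint, then $F_1\vee F_2$ denotes the admissible map that equals $F_j$ on $\{F_j\neq*\}$ and $*$ elsewhere.

\begin{lemma}\label{lem:hopf}
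Let $\delta$ be a $\Z_p$-valued function on the admissible maps that is invariant under admissible homotopies and satisfies $\delta(F_1\vee F_2)=\delta(F_1)+\delta(F_2)$. Then there is a unique $\alpha\in\check H_n(X,A;\Z_p)$ with $F_*\alpha=\delta(F)\cdot[\Sp^n]$ for all admissible $F$.
\end{lemma}

\begin{proof}
Since $\Ha^{n+1}(X)=0$, we have $\dim X\leq n$ \cite[Chapter VII]{HW}. By Hopf's classification theorem \cite[Chapter VIII]{HW}, applied to $X/A$ if $A\neq\emptyset$, pulling back the generator identifies the homotopy classes of maps $(X,A)\to(\Sp^n,*)$ with $\check H^n(X,A;\Z)$. Thus $\delta$ is a function on this group.

We check that it is additive. Given admissible $F_1,F_2$, the compact set $(F_1,F_2)(X)$ is null in $\Sp^n\times\Sp^n$. It therefore misses a product $V_1\times V_2$ of small balls away from $*$. Compose $F_j$ with a Lipschitz map of degree one that sends $\Sp^n\setminus V_j$ to $*$. Then $F_1\vee F_2$ is defined and represents the sum of the two classes.

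Finally, $H_n(P,P';\Z_p)=\operatorname{Hom}(H^n(P,P';\Z),\Z_p)$ for finite simplicial pairs of dimension at most $n$. Passing to the limit over nerves gives $\check H_n(X,A;\Z_p)=\operatorname{Hom}(\check H^n(X,A;\Z),\Z_p)$, and the lemma follows.
\end{proof}

For an open ball $V\subset\R^n$, let $c_V\colon\R^n\to\Sp^n$ be a Lipschitz map that restricts to an orientation preserving diffeomorphism $V\to\Sp^n\setminus\{*\}$ and equals $*$ outside $V$. Fix $\alpha\in\check H_n(X,A;\Z_p)$. Let $f\colon X\to\R^n$ be continuous, let $U\subset\Omega$ be open, and let $y\notin f(\partial U)$, where the boundary is taken in $X$. Choose a ball $V\ni y$ with $\overline V\cap f(\partial U)=\emptyset$ and put
\begin{equation}\label{eq:collapse}
F=c_V\circ f\ \text{ on }U,\qquad F=*\ \text{ on }X\setminus U.
\end{equation}
We define $\deg_\alpha(f,U,y)\in\Z_p$ by $F_*\alpha=\deg_\alpha(f,U,y)\cdot[\Sp^n]$. If $x\in\Omega$ is isolated in its fiber, we put $\deg_\alpha(f,x)=\deg_\alpha(f,U,f(x))$ for a small neighborhood $U$ of $x$. For the fundamental class of a manifold these are the usual degrees. The following properties follow in the usual way from homotopy invariance and the homology of a wedge of spheres.
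\begin{enumerate}[label=(D\arabic*)]
\item $\deg_\alpha(f,U,y)$ is locally constant in $y$ and depends on $f$ only through $f|_{\partial U}$.
\item If $U_1,\dots,U_m\subset U$ are disjoint open sets that cover $\overline U\cap f^{-1}(y)$, then $\deg_\alpha(f,U,y)=\sum_j\deg_\alpha(f,U_j,y)$.
\item If $x$ is isolated in its fiber and a continuous map $\psi\colon\R^n\to\R^n$ has an invertible derivative at $f(x)$, then $\deg_\alpha(\psi\circ f,x)=\sgn\det D_{f(x)}\psi\cdot\deg_\alpha(f,x)$.
\end{enumerate}
If $f^{-1}(y)$ is finite and $B\subset\Omega$ is arbitrary, we set
$$\deg_\alpha(f,B,y)=\sum_{x\in B\cap f^{-1}(y)}\deg_\alpha(f,x).$$
By (D2), this agrees with the previous definition when both apply. For compact $K\subset\Omega$ it equals $\deg_\alpha(f,N_{1/j}(K),y)$ for all large $j$. Hence $\deg_\alpha(f,K,\cdot)$ is measurable when $f$ is Lipschitz.

\section{Metric currents}\label{sec:currents}

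\subsection{Integer rectifiable currents}
We follow \cite{AK} and write $\cI_k$ and $\bI_k$ for the groups of integer rectifiable and integral currents, $\bM$ for the mass, and $\bN(T)=\bM(T)+\bM(\partial T)$. Every $S\in\cI_n(X)$ satisfies
$$S\on\Omega=\sum_i\varphi_{i\#}\bb{s_i}$$
with unique $s_i\in L^1(K_i,\Z)$. Let $s=|s_i|\circ\varphi_i^{-1}$ on $E_i$ and $s=0$ elsewhere. By \cite[Lemma 9.2 and Theorem 9.5]{AK},
\begin{equation}\label{eq:mass}
n^{-n/2}\,s\,\Ha^n\leq\norm{S\on\Omega}\leq2^n\omega_n^{-1}\,s\,\Ha^n.
\end{equation}
Conversely, every family $(s_i)$ for which $s$ is integrable defines such a current.

For a Lipschitz map $f\colon X\to\R^n$ and a Borel set $B\subset X$, define $m_S(f,B,\cdot)\in L^1(\R^n,\Z)$ by $f_\#(S\on B)=\bb{m_S(f,B,\cdot)}$. If $B\subset\Omega$, the area formula gives, for almost all $y$,
\begin{equation}\label{eq:push}
m_S(f,B,y)=\sum_i\ \sum_{z\in\varphi_i^{-1}(B\cap f^{-1}(y))}s_i(z)\,\sgn\det D_z(f\circ\varphi_i).
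\end{equation}

\subsection{Flat currents modulo $p$}\label{sec:flat}
A flat $k$-current in $l^\infty$ is a sum $Q_0+\partial Q_1$ with $Q_0\in\cI_k(l^\infty)$ and $Q_1\in\cI_{k+1}(l^\infty)$. Following \cite{AKatz}, its flat norm modulo $p$ is
$$\cF_p(T)=\inf\{\bM(U)+\bM(V)\colon T=U+\partial V+pQ\},$$
where $U\in\cI_k(l^\infty)$, $V\in\cI_{k+1}(l^\infty)$ and $Q$ is flat. We write $\cF=\cF_0$.

\begin{definition}
A current $S\in\cI_n(X)$ is a cycle modulo $p$ relative to $A$ if for every $\epsilon>0$ there is $R\in\cI_{n-1}(l^\infty)$ with $\spt R\subset N_\epsilon(A)$ and $\cF_p(\partial S-R)<\epsilon$.
\end{definition}

For $A=\emptyset$ this means $\cF_p(\partial S)=0$, which for $p=0$ means $\partial S=0$. If $p\geq2$ and the multiplicities of $S\in\cI_n(X)$ are at most $p/2$ in absolute value, then the $p$-mass measure $\norm{S}_p$ equals $\norm{S}$; see \cite[Theorem 10.5]{AKatz}.

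\subsection{Approximation}
Lipschitz chains are dense in $\cI_n(l^\infty)$ with respect to mass: extend the parametrizing maps to $\R^n$ and approximate the multiplicities by step functions. Let $S\in\cI_n(X)$, let $S'$ be a Lipschitz chain, and let $f,g$ be $L$-Lipschitz maps on $l^\infty$ with values in $l^\infty$ or $\R^m$, where $L\geq1$. The homotopy formula \cite[Section 2]{Wenger} gives
\begin{equation}\label{eq:homotopy}
\cF(f_\#S-g_\#S)\leq2L^n\bM(S-S')+CL^n\,\bN(S')\sup_{\spt S'}\norm{f-g}.
\end{equation}
For $n$-currents in $\R^n$ the flat norm equals the mass. If $f_j\to f$ uniformly on $X$ with bounded Lipschitz constants, we can extend the maps so that the same holds on $l^\infty$. Applying \eqref{eq:homotopy} to $S\on B$ then yields
\begin{equation}\label{eq:continuity}
m_S(f_j,B,\cdot)\to m_S(f,B,\cdot)\quad\text{in }L^1(\R^n).
\end{equation}

The next lemma is a variant of the Federer--Fleming deformation theorem.

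\begin{lemma}\label{lem:deform}
Let $S\in\cI_n(X)$ and $\epsilon>0$. There exist a finite subcomplex $W$ of the $n$-skeleton of a cubical grid in some $\R^N$, a Lipschitz map $g\colon X\to W$ and a $1$-Lipschitz map $\iota\colon\R^N\to l^\infty$ with the following properties. The cubes of $W$ have diameter less than $\epsilon$, we have $\norm{\iota(g(x))-x}<\epsilon$ for all $x\in X$, and $\cF(S-\iota_\#g_\#S)<\epsilon$.
\end{lemma}

\begin{proof}
Choose a Lipschitz chain $S'$ with $\bM(S-S')<\epsilon/8$, and put $K=X\cup\spt S'$. Let $\eta>0$. As $K$ is compact, there is $N>n$ such that the projection $\pi$ onto the first $N$ coordinates satisfies $\norm{x-x'}\leq\norm{\pi x-\pi x'}_\infty+\eta$ on $K$. Define
$$\iota(v)_j=\inf_{x\in K}\big(x_j+\norm{v-\pi x}_\infty\big).$$
Then $\iota$ and $\iota\circ\pi$ are $1$-Lipschitz, and $\norm{\iota(\pi x)-x}\leq\eta$ on $K$. If $\eta<\epsilon/2$ is small enough, \eqref{eq:homotopy} gives $\cF(S-\iota_\#S_1)<\epsilon/2$ for $S_1=\pi_\#S$.

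From now on, constants depend only on $N$. Let $W'$ be the $(N-n-1)$-skeleton dual to the unit grid and let $u=d(\cdot,W')$. The function $u$ is bounded, and $u^{-n}$ is periodic and locally integrable. There is a retraction $\sigma$ of $\R^N\setminus W'$ onto the $n$-skeleton with $|\sigma(x)-x|\leq C$ and local Lipschitz constant at most $C/u$ \cite[4.2.6]{Federer}. For $\rho>0$ and $a\in[0,1]^N$, put $\sigma_a(x)=\rho(\sigma(x/\rho+a)-a)$.

Let $S_1'$ be a Lipschitz chain in $\R^N$. The compact set $Y=\pi(X)\cup\spt S_1'$ is $\Ha^{n+1}$-null, and so are its projections to the $(n+1)$-dimensional coordinate planes. Hence $Y/\rho+a$ misses $W'$ for almost all $a$, and then $\sigma_a$ is Lipschitz on $Y$. By Fubini's theorem and Chebyshev's inequality, we can choose such an $a$ with
$$\int u(x/\rho+a)^{-n}\,d\nu(x)\leq C\nu(\R^N)$$
for each of the measures $\nu=\norm{S_1-S_1'}$, $\norm{S_1'}$ and $\norm{\partial S_1'}$. The mass estimates for pushforwards and straight-line homotopies \cite[4.1.9, 4.1.14]{Federer} now give
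$$\cF(S_1-\sigma_{a\#}S_1)\leq C\bM(S_1-S_1')+C\rho\,\bN(S_1').$$
We first choose $S_1'$ close to $S_1$ and then $\rho$ small. The map $g=\sigma_a\circ\pi$ has the required properties.
\end{proof}

\section{Lipschitz maps and degree}\label{sec:degree}

In this section we fix $\alpha\in\check H_n(X,A;\Z_p)$ and write $\deg=\deg_\alpha$.

\begin{lemma}\label{lem:local}
Let $f,g\colon X\to\R^n$ be Lipschitz maps that agree on a compact set $K\subset\Omega$. Then, for almost all $y\in\R^n$, we have $\deg(f,x)=\deg(g,x)$ for every $x\in K\cap f^{-1}(y)$.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant for both maps. Let $r>0$ be so small that $U=N_{2r}(K)$ has closure in $\Omega$. Choose a $(1/r)$-Lipschitz function $\chi\colon X\to[0,1]$ that equals $1$ on $N_r(K)$ and $0$ outside $U$, and put
$$h=f+\chi\cdot(g-f).$$
Since $|g-f|\leq4Lr$ on $U$, the map $h$ is $7L$-Lipschitz. It agrees with $f$ on $\partial U$ and with $g$ near $K$.

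Suppose that $y\notin f(\overline U\setminus K)\cup h(\overline U\setminus K)$ has finite fibers under $f$ and $g$. Then (D1) and (D2) give
$$\deg(f,K,y)=\deg(f,U,y)=\deg(h,U,y)=\deg(g,K,y).$$
The excluded points form a set of measure at most $2(7L)^n\Ha^n(\overline U\setminus K)$. This tends to $0$ as $r\to0$, because $K$ is closed and $\Ha^n(X)<\infty$. Hence $\deg(f,K,\cdot)=\deg(g,K,\cdot)$ almost everywhere.

Apply this to the intersections of $K$ with the closed balls that have rational radius and center in a countable dense set. These balls separate the points of any finite fiber, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $f\colon X\to\R^n$ be Lipschitz. There is a null set $\mathcal N\subset\R^n$, containing all points with infinite fiber, such that
$$\{x\in\Omega\colon f(x)\notin\mathcal N,\ \deg(f,x)\neq0\}$$
is covered by countably many compact sets on which $f$ is bi-Lipschitz.
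\end{lemma}

\begin{proof}
Let $L=\Lip(f)$ and $\mu=f_\#\Ha^n$. Fix $a\in\Omega$ and $0<\rho<d(a,A)$. For $t\in(0,\rho)$, put $\Sigma_t=\{x\colon d(a,x)=t\}$ and
$$G_t=\{y\in\R^n\setminus f(\Sigma_t)\colon\deg(f,B(a,t),y)\neq0\}.$$
By (D1) and (D2), the set $\{(t,y)\colon y\in G_t\}$ is open and bounded, and $\partial G_t\subset f(\Sigma_t)$. Define
$$u_{a,\rho}(y)=\leb^1(\{t\in(0,\rho)\colon y\in G_t\}).$$
An open set $G$ with $\Ha^{n-1}(\partial G)<\infty$ has perimeter measure at most $\Ha^{n-1}\on\partial G$ \cite[Proposition 3.62]{AFP}. Together with \eqref{eq:eilenberg}, this shows that for every open $V\subset\R^n$,
$$|Du_{a,\rho}|(V)\leq L^{n-1}\int^*\Ha^{n-1}(\Sigma_t\cap f^{-1}(V))\,dt\leq CL^{n-1}\mu(V).$$
Thus $u_{a,\rho}\in BV(\R^n)$. Let $\mathcal M\mu$ be the maximal function of $\mu$. By the pointwise inequality for $BV$ functions \cite[Lemma 7.3]{AK}, for all $y,y'$ outside a null set,
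\begin{equation}\label{eq:maximal}
|u_{a,\rho}(y)-u_{a,\rho}(y')|\leq CL^{n-1}\big(\mathcal M\mu(y)+\mathcal M\mu(y')\big)|y-y'|.
\end{equation}

Let $D\subset\Omega$ be countable and dense. Let $\mathcal N$ be the union of these null sets for $a\in D$ and rational $\rho$, the set $\{\mathcal M\mu=\infty\}$, and the set of points with infinite fiber. Given $b\in D$, a rational $\rho<d(b,A)/2$ and an integer $m$, let $Z$ be the set of all $x\in B(b,\rho/2)$ with
$$f(x)\notin\mathcal N,\quad\mathcal M\mu(f(x))\leq m,\quad\deg(f,x)\neq0,\quad f^{-1}(f(x))\cap B(b,2\rho)=\{x\}.$$
These countably many sets cover the set in the statement.

If $x\in Z$ and $a\in D\cap B(b,\rho/2)$, then $f(x)\in G_t$ exactly when $t>d(a,x)$. Therefore $u_{a,\rho}(f(x))=\rho-d(a,x)$. For $x,x'\in Z$, inequality \eqref{eq:maximal} becomes
$$|d(a,x)-d(a,x')|\leq2CL^{n-1}m\,|f(x)-f(x')|.$$
Letting $a\to x$ shows that $f$ is bi-Lipschitz on $Z$, and hence on its closure.
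\end{proof}

We define the \emph{multiplicities} $\theta_i\colon K_i\to\Z_p$ of $\alpha$ almost everywhere by
$$\theta_i(z)=\deg(\xi_i,E_i,z)=\deg(\xi_i,\varphi_i(z)).$$
They are measurable. If $p=0$, we put $\theta_\alpha=|\theta_i|\circ\varphi_i^{-1}$ on $E_i$ and $\theta_\alpha=0$ elsewhere. We say that $\alpha$ has \emph{integrable multiplicity} if $\theta_\alpha\in L^1(\Ha^n)$.

\begin{proposition}\label{prop:formula}
Let $f\colon X\to\R^n$ be Lipschitz. For almost all $y\in\R^n$ and every $x\in\Omega\cap f^{-1}(y)$, the following holds. If $x\notin\bigcup_iE_i$, then $\deg(f,x)=0$. If $x=\varphi_i(z)$, then $D_z(f\circ\varphi_i)$ is invertible and
$$\deg(f,x)=\theta_i(z)\,\sgn\det D_z(f\circ\varphi_i).$$
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:rect}, the choice of the $E_i$, and the fact that $f$ maps null sets to null sets.

Let $\psi\colon\R^n\to\R^n$ be a Lipschitz extension of $f\circ\varphi_i$. Then $f=\psi\circ\xi_i$ on $E_i$. By the area formula, for almost all $y$, every $z\in K_i\cap\psi^{-1}(y)$ is a density point of $K_i$ at which $\psi$ has an invertible derivative and $\xi_i^{-1}(z)$ is finite. Lemma \ref{lem:local} and (D3) now give
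$$\deg(f,\varphi_i(z))=\deg(\psi\circ\xi_i,\varphi_i(z))=\sgn\det D_z\psi\cdot\theta_i(z)$$
for almost all $y$ and all such $z$.
\end{proof}

In particular, $\theta_\alpha$ does not depend on the maps $\varphi_i$ and $\xi_i$. If $X$ is an oriented manifold, $A=\partial X$ and $\alpha=[X]$, then $\theta_\alpha$ is the index function $\theta_X$ of the introduction.

\section{Cycles and homology}\label{sec:homology}

We say that $S\in\cI_n(X)$ \emph{represents} $\alpha\in\check H_n(X,A;\Z_p)$ if
$$m_S(f,B,y)=\deg_\alpha(f,B,y)\quad\text{in }\Z_p\text{ for almost all }y,$$
whenever $f\colon X\to\R^n$ is Lipschitz and $B\subset\Omega$ is Borel. Comparing \eqref{eq:push} with Proposition \ref{prop:formula}, we obtain
\begin{equation}\label{eq:represent}
S\text{ represents }\alpha\iff s_i=\theta_i\text{ in }\Z_p\text{ almost everywhere on each }K_i.
\end{equation}
For the forward implication, take $f=\xi_i$ and $B=E_i$.

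\begin{proposition}\label{prop:iscycle}
If $S$ represents $\alpha$, then $S$ is a cycle modulo $p$ relative to $A$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$ and let $W$, $g$ and $\iota$ be given by Lemma \ref{lem:deform}. Let $W_0$ be the union of the closed cubes of $W$ that meet $g(A)$. Then $\iota(W_0)\subset N_{2\epsilon}(A)$. Since $\dim W\leq n$, the class $g_*\alpha\in H_n(W,W_0;\Z_p)$ is a relative cellular cycle $\sum_\tau a_\tau\tau$, where $\tau$ runs through the oriented $n$-cubes not contained in $W_0$.

Let $\pi_\tau$ be the orthogonal projection onto the plane of $\tau$, and let $U_\tau\subset\Omega$ be the preimage under $g$ of the relative interior of $\tau$. For interior points $y$ of $\tau$ we have $a_\tau=\deg_\alpha(\pi_\tau\circ g,U_\tau,y)$. As $S$ represents $\alpha$, the multiplicity of $g_\#S$ is congruent to $a_\tau$ almost everywhere on $\tau$.

Lift the $a_\tau$ to integers and put $P=\sum_\tau a_\tau\bb{\tau}$. Then
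$$g_\#S=P+S_0+pS_1\qquad\text{and}\qquad\partial P=R_0+pR_1,$$
where $S_0,S_1$ are integer rectifiable, $R_0,R_1$ are polyhedral, and $S_0,R_0$ are supported in $W_0$. Choose a polyhedral chain $P_0$ in $W_0$ with $\bM(S_0-P_0)<\epsilon$. The current $R=\iota_\#(R_0+\partial P_0)$ is supported in $N_{2\epsilon}(A)$, and $\cF_p(\partial S-R)<2\epsilon$.
\end{proof}

The converse begins with a form of the constancy theorem.

\begin{lemma}\label{lem:constancy}
Let $S$ be a cycle modulo $p$ relative to $A$, and let $f\colon X\to\R^n$ be Lipschitz and constant near $A$. Then $m_S(f,X,\cdot)=0$ in $\Z_p$ almost everywhere.
\end{lemma}

\begin{proof}
Extend $f$ to a Lipschitz map on $l^\infty$ that is constant on some $N_\eta(A)$. For $\epsilon<\eta$, write
$$\partial S=R+U+\partial V+p(Q_0+\partial Q_1),$$
with integer rectifiable currents such that $\spt R\subset N_\epsilon(A)$ and $\bM(U)+\bM(V)<\epsilon$. Since $n\geq2$, we have $f_\#R=0$. Define $v\in L^1(\R^n,\Z)$ by $\bb{v}=f_\#(S-V-pQ_1)$. Then $\partial\bb{v}=f_\#U+pf_\#Q_0$, so $v\in BV(\R^n)$.

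The set $G=\{v\notin p\Z\}$ has finite measure and finite perimeter. At $\Ha^{n-1}$-almost every point of its reduced boundary, the jump of $v$ is not in $p\Z$, and so $f_\#U$ has non-zero multiplicity there. Hence the perimeter of $G$ is at most $C\epsilon$, where $C$ is independent of $\epsilon$. The isoperimetric inequality gives $\leb^n(G)\leq C\epsilon^{n/(n-1)}$. Moreover, $m_S(f,X,\cdot)$ is congruent to $v$ outside a set of measure at most $\bM(f_\#V)\leq C\epsilon$. Let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:represents}
Every cycle $S\in\cI_n(X)$ modulo $p$ relative to $A$ represents exactly one class $\alpha\in\check H_n(X,A;\Z_p)$.
\end{proposition}

\begin{proof}
Let $F\colon X\to\Sp^n$ be admissible and let $m$ be the multiplicity of $F_\#S$. Apply Lemma \ref{lem:constancy} to the composition of $F$ with the orthogonal projection onto a hyperplane through the origin. It shows that $m\bmod p$ is invariant, almost everywhere, under the reflection in this hyperplane. Reflections generate the orthogonal group, so $m\bmod p$ is almost everywhere equal to a constant $\delta(F)\in\Z_p$. Clearly $\delta(F_1\vee F_2)=\delta(F_1)+\delta(F_2)$.

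Let $(F_t)$ be an admissible homotopy and fix $t$. Let $\pi$ be the projection along the last coordinate, and put $B=F_t^{-1}(\{x_{n+1}>1/2\})$. For $t'$ close to $t$, we have
$$F_{t'}^{-1}(\{x_{n+1}>3/4\})\subset B\subset F_{t'}^{-1}(\{x_{n+1}>0\}).$$
Hence $m_S(\pi\circ F_{t'},B,\cdot)$ is congruent to $\delta(F_{t'})$, up to a fixed sign, on a fixed disc. By \eqref{eq:continuity}, $\delta(F_{t'})=\delta(F_t)$ for $t'$ close to $t$. Thus $\delta$ is invariant under admissible homotopies, and Lemma \ref{lem:hopf} yields a class $\alpha$ with $F_*\alpha=\delta(F)\cdot[\Sp^n]$.

We show that $S$ represents $\alpha$. Let $U=N_r(E_i)$ with $r$ so small that $\overline U\subset\Omega$. The map \eqref{eq:collapse} associated with $f=\xi_i$ and a ball $V$ is admissible. Therefore $m_S(\xi_i,U,\cdot)$ and $\deg_\alpha(\xi_i,U,\cdot)$ agree in $\Z_p$ almost everywhere on $V$, and hence almost everywhere outside $\xi_i(\partial U)$. It follows that $s_i=\theta_i$ in $\Z_p$ almost everywhere outside $\xi_i(\overline U\setminus E_i)$. The measure of this set tends to $0$ as $r\to0$, so \eqref{eq:represent} applies.

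Finally, for any class $\beta$ and any admissible $F$, the coefficient of $F_*\beta$ is the degree $\deg_\beta(f,U,\cdot)$ near the origin. Here $U$ is the preimage under $F$ of the open hemisphere opposite to $*$, and $f$ is the composition of $F$ with a suitably oriented projection. If $S$ represents $\beta$, this coefficient equals $\delta(F)$. By Lemma \ref{lem:hopf}, $\beta=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cech}]
We send a cycle to the class that it represents. This is additive, and by \eqref{eq:represent} it is well defined and injective on $\mathcal Z_n(X,A;p)$.

Let $\alpha$ be a class with multiplicities $\theta_i$. If $p\geq2$, choose measurable integer lifts $s_i$ of $\theta_i$ with $|s_i|\leq p/2$. Since $\Ha^n(X)<\infty$, these define a current $T=\sum_i\varphi_{i\#}\bb{s_i}\in\cI_n(X)$. It represents $\alpha$ by \eqref{eq:represent}, and it is a cycle by Proposition \ref{prop:iscycle}. If $p=0$, the only choice is $s_i=\theta_i$. By \eqref{eq:mass}, this defines a current of finite mass precisely when $\theta_\alpha$ is integrable.
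\end{proof}

\section{Metric manifolds}\label{sec:manifolds}

\subsection{Existence and uniqueness}
Let $X$ be a metric $n$-manifold of finite measure and let $A=\partial X$. \v Cech and singular homology agree for this pair. If $p=2$ or if $X$ is oriented, then $\check H_n(X,\partial X;\Z_p)\cong\Z_p$ is generated by the fundamental class $[X]$.

\begin{proof}[Proof of Theorem \ref{thm:modp}]
Let $T$ be the representative of $[X]$ constructed in the proof of Theorem \ref{thm:cech}. Then $\norm{T}(\partial X)=0$ and (1) holds. Property (4) follows from \eqref{eq:mass}. A cycle $S$ as in (3) represents some class $k[X]$ by Proposition \ref{prop:represents}, so (3) follows from \eqref{eq:represent}.

Let $\varphi$ be as in (2). Let $V$ be a small ball in the interior of $M$, and let $\kappa\colon M\to\R^n$ be a Lipschitz map that is a chart near $\overline V$, positively oriented if $p\neq 2$. Then $U=\varphi^{-1}(V)$ does not meet $\partial X$, and $\deg(\kappa\circ\varphi,U,y)=\deg(\varphi,\Z_p)$ for $y\in\kappa(V)$. Since $T$ represents $[X]$, the multiplicity of $\varphi_\#T$ is congruent to $\deg(\varphi,\Z_p)$ almost everywhere on $V$. As $\partial M$ is null in $M$, this proves (2).

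Finally, every non-empty open set in $X$ contains a coordinate ball $U$ in the interior of $X$. A Lipschitz approximation $f$ of the coordinate map satisfies $\deg(f,U,y)=\pm1$ for all $y$ in some ball. Thus $T\on U\neq0$, and $\spt T=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
The class $k[X]$ has multiplicity $|k|\theta_X$. If $\theta_X$ is not integrable, then every relative cycle represents the zero class and therefore vanishes on $X\setminus\partial X$. If $\theta_X$ is integrable, then $[X]$ has a representative $T$ with $\norm{T}(\partial X)=0$. Properties (1)--(3) follow as above, and the mass bounds are \eqref{eq:mass}.

Let $X$ and $M$ be as in Definition \ref{def:mfc}. By what we have shown, a metric fundamental class can exist only if $\theta_X$ is integrable, and it is then a multiple $kT$. A Lipschitz map $X\to M$ of degree $\pm1$, obtained by approximating a homeomorphism, shows that $k=1$. Finally, $\norm{T}\leq C\Ha^n$ for some $C$ if and only if $\theta_X\in L^\infty$.
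\end{proof}

\subsection{Lipschitz-volume rigidity}
We first show that $f$ is monotone, and then compare the lengths of generic segments with those of their preimages. Length comparisons along generic curves also underlie \cite{MN,Zust}.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
For every Borel set $B\subset X$ we have
$$\Ha^n(M)\leq\Ha^n(f(B))+\Ha^n(f(X\setminus B))\leq\Ha^n(B)+\Ha^n(X\setminus B)=\Ha^n(M).$$
Hence $\Ha^n(f(B))=\Ha^n(B)$, and disjoint Borel sets have essentially disjoint images. Using a countable base, we see that almost every fiber of $f$ is a single point.

We work with coefficients in $\Z_2$. Let $Z\subset X$ be the set where the current $T$ of Theorem \ref{thm:modp} has multiplicity one. Since $\spt T=X$, the set $Z$ meets every non-empty open set in positive measure. By Proposition \ref{prop:formula}, applied in charts of $M$, for almost all $y\in M$ the local degree of $f$ at the unique preimage of $y$ is $1$ if this point lies in $Z$, and $0$ otherwise.

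Let $V\subset M$ be open and connected, and let $U$ be a component of $f^{-1}(V)$. The map $f\colon U\to V$ is proper, so it has a degree in $\Z_2$. This degree is $1$, because $f(U\cap Z)$ has positive measure. Thus $f(U)=V$. Since almost every fiber is a point, $f^{-1}(V)$ is connected. By intersecting nested neighborhoods, we conclude that the preimage of every continuum is a continuum.

The case $V=M$ shows that almost every fiber consists of a point of local degree $1$. By Lemma \ref{lem:rect}, $X$ is therefore the union of a null set $X_0$ and Borel sets $B_j$ with disjoint images, on each of which $f$ is bi-Lipschitz. The inverse of $f|_{B_j}$ preserves measure and does not decrease distances. By the area formula \cite{Kirchheim}, its metric derivative is almost everywhere a norm that dominates the Riemannian norm and has Jacobian one. So the two norms coincide. Fix $\epsilon>0$. After subdividing the $B_j$ according to \cite[Lemma 4]{Kirchheim} and enlarging $X_0$ by a null set, we may assume that these inverses are $(1+\epsilon)$-Lipschitz.

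Let $\kappa$ be a $(1+\epsilon)$-bi-Lipschitz chart from an open set $V\subset M$ onto a Euclidean ball, and let $x,x'\in f^{-1}(V)$. For small $r>0$, the sets $G=\kappa(f(B(x,r)))$ and $G'=\kappa(f(B(x',r)))$ have positive measure. So there is $v\neq0$ such that $G\cap(G'-v)$ has positive measure. By \eqref{eq:eilenberg}, the preimage under $\kappa\circ f$ of almost every line parallel to $v$ meets $X_0$ in an $\Ha^1$-null set. Choose $z\in G\cap(G'-v)$ on such a line and let $\gamma=\kappa^{-1}([z,z+v])$. The continuum $f^{-1}(\gamma)$ meets both $B(x,r)$ and $B(x',r)$. Hence
$$d(x,x')-2r\leq\Ha^1(f^{-1}(\gamma))\leq(1+\epsilon)\Ha^1(\gamma)\leq(1+\epsilon)^3\big(d(f(x),f(x'))+2r\big).$$
Letting $r\to0$ gives $d(x,x')\leq(1+\epsilon)^3d(f(x),f(x'))$. This extends to all $x,x'\in X$: subdivide a geodesic from $f(x)$ to $f(x')$ finely and choose preimages of the subdivision points. Since $\epsilon$ was arbitrary, $f$ is an isometry.
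\end{proof}

\section{Examples}\label{sec:examples}

In this section $n\geq3$, and $c,C>0$ denote constants that depend only on $n$.

\subsection{Branched spheres}
Write $\Sp^n\subset\R^{n-1}\times\mathbb C$ and $\Sp^{n-2}=\Sp^n\cap(\R^{n-1}\times\{0\})$, and assume that $*\in\Sp^{n-2}$. The winding map $w_k(a,re^{it})=(a,re^{ikt})$ is Lipschitz, has degree $k$, and has Jacobian $k$ almost everywhere. Let $\mathbb D\subset\mathbb C$ be the closed unit disc.

\begin{lemma}\label{lem:branched}
For every $k\geq2$ there exist a topological $n$-sphere $Y\subset\Sp^n\times\mathbb D$ and a compact set $\Sigma\subset\Sp^n$ with $\Ha^n(\Sigma)=(1-1/k)\Ha^n(\Sp^n)$ such that:
\begin{enumerate}
\item the projection $\pi\colon Y\to\Sp^n$ has degree $\pm k$, and $\pi^{-1}(x)=\{(x,0)\}$ for $x\in\Sigma$;
\item over $\Sp^n\setminus\Sigma$, the set $Y$ is locally a disjoint union of $k$ graphs of smooth functions whose derivatives have norm at most $1$.
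\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Oxtoby and Ulam \cite[Theorem 2]{OU}, any two non-atomic Borel probability measures of full support on $\Sp^n$ are related by a homeomorphism. (The theorem is stated for the cube and homeomorphisms fixing its boundary; collapse the boundary to a point.) Let $\sigma_m$ be the normalized volume on $\Sp^m$. The measure $(1-1/k)\sigma_{n-2}+\sigma_n/k$ is non-atomic because $n\geq3$. Let $h$ be a homeomorphism that pushes it forward to $\sigma_n$. Then $\Sigma=h(\Sp^{n-2})$ has the required measure.

On $O=\Sp^n\setminus\Sigma$, define $\gamma_0\colon O\to\Sp^1$ by $\gamma_0(h(a,z))=z/|z|$. Approximate $\gamma_0$ by a smooth map $\gamma=\gamma_0e^{i\tau}$, where $\tau\colon O\to\R$ is continuous. Choose a continuous function $\lambda\colon\Sp^n\to[0,1]$ that vanishes on $\Sigma$, is smooth and positive on $O$, and satisfies $|D\lambda|+\lambda|D\gamma|\leq1$ there. For this, sum a partition of unity on $O$, consisting of compactly supported functions, with sufficiently small positive weights. Put
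$$Y=(\Sigma\times\{0\})\cup\{(x,w)\in O\times\mathbb C\colon w^k=\lambda(x)^k\gamma(x)\}.$$
Property (2) is immediate. The map
$$(a,re^{it})\mapsto\big(x,\lambda(x)e^{i(t+\tau(x)/k)}\big),\qquad x=h(w_k(a,re^{it})),$$
with second coordinate $0$ when $r=0$, is a continuous bijection $\Sp^n\to Y$. It identifies $\pi$ with $h\circ w_k$, which proves (1).
\end{proof}

We identify $\Sigma$ with $\Sigma\times\{0\}$ and note three consequences. First,
$$\Ha^n(Y)\leq\Ha^n(\Sigma)+2^{n/2}k\,\Ha^n(\Sp^n\setminus\Sigma)\leq C.$$
Second, $\pi$ is isometric on $\Sigma$ and has local degree $\pm k$ at each of its points. Hence $\theta_Y=k$ almost everywhere on $\Sigma$. Third, a geodesic in $\Sp^n$ starting at $\pi(y)$ has a lift starting at $y$ that is at most $\sqrt2$ times as long. To see this, lift it by (2) on each interval that it spends outside $\Sigma$; the second coordinate tends to $0$ at endpoints in $\Sigma$.

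\medskip

Let $I=[-1,1]$, and identify $I^n$ with $I^n\times\{0\}\subset\R^{n+2}$. We place $Y$ in $(-\frac12,\frac12)^n\times(0,\frac12)^2$ by a smooth embedding of $\Sp^n\times\mathbb D$ that does not depend on $k$. The set $I^n\cup Y$ is $\Ha^{n+1}$-null, so it does not separate any connected open set. We can therefore join the origin to a point $y_0\in Y\setminus\Sigma$ by a smooth embedded arc in $(-\frac12,\frac12)^{n+2}$ that meets $I^n\cup Y$ only at its endpoints, and there orthogonally. Remove small smooth discs around the endpoints, and connect their boundaries by a thin smooth tube of measure at most $1$ along the arc. We call the resulting set $D_k$.

By the generalized Schoenflies theorem \cite{Brown}, $D_k$ is a topological $n$-disc with boundary $\partial I^n$. It agrees with $I^n$ outside $(-\frac12,\frac12)^{n+2}$, agrees with $Y$ near $\Sigma$, and is smooth away from $\Sigma$. Moreover, $\Ha^n(D_k)\leq C$ and $\Ha^n(\Sigma)\geq c$. By the lifting property, the length metric of $D_k$ induces the original topology, and locally on $\Sigma$ it is at most $C$ times the Euclidean metric. In particular, $D_k$ has finite intrinsic diameter $\ell_k$.

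\subsection{The construction}\label{sec:construction}
Let $M\subset\R^N$ be a closed, connected smooth $n$-manifold, where $N\geq n+2$. After flattening $M$ near a point and applying a similarity, we may assume that $M\cap[-2,2]^N=[-2,2]^n\times\{0\}$. Let $k_j\geq2$ be integers.

Put $\Gamma_0=I^n$. Given a finite union $\Gamma_{j-1}$ of dyadic cubes, subdivide it into dyadic cubes $\hat q$ of a side length $t_j$ with $t_j(1+\ell_{k_j})<1/j$. Let $q\subset\hat q$ be the concentric closed cube of side length $r_j=2^{-j}t_j$. We obtain $\Gamma_j$ by removing the interiors of these cubes $q$, which we call the cubes of generation $j$. The cubes of all generations are pairwise disjoint, and $\Gamma=\bigcap_j\Gamma_j$ has positive measure. Those of generation $j$ have total measure comparable to $2^{-jn}$.

Let $X\subset\R^N$ be obtained from $M$ by replacing every cube $q$ of generation $j$ with the copy $D_q$ of $D_{k_j}$ under the homothety taking $I^n$ to $q$. We have replaced disjoint discs by disjoint discs with the same boundaries, and their diameters tend to $0$. Hence $X$ is homeomorphic to $M$. It is $n$-rectifiable, and $\Ha^n(X)\leq\Ha^n(M)+C$.

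The projection $X\cap(-2,2)^N\to(-2,2)^n$ is proper, has degree $\pm1$, and has exactly one preimage over each point of $\Gamma$. So it has local degree $\pm1$ at all points of $\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm:example}]
The index $\theta_X$ equals $k_j$ almost everywhere on the copies of $\Sigma$ of generation $j$, and it equals $1$ almost everywhere on the rest of $X$. Thus $\theta_X\in L^1$ if and only if $\sum_jk_j2^{-jn}<\infty$, and $\theta_X\in L^\infty$ if and only if $(k_j)$ is bounded. By Theorem \ref{thm:integral}, the choice $k_j=4^{jn}$ gives $X_1$, and the choice $k_j=j+1$ gives $X_2$.

It remains to consider the length metric. A segment in $[-2,2]^n$ with endpoints outside the open cubes $q$ can be rerouted along the boundaries $\partial q$, at the cost of a factor $C$ in length. So the length metric is bi-Lipschitz equivalent to the Euclidean metric on the complement of these open cubes in $M$. Together with the properties of $D_k$ and the fact that $t_j\ell_{k_j}\to0$, this shows that the length metric induces the same topology on $X$. In particular, it is geodesic. It also shows that $X$ is a countable union of Borel sets on which the two metrics are bi-Lipschitz equivalent with a uniform constant. Hence the two Hausdorff measures are comparable, $X$ remains rectifiable, and the index function is unchanged.
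\end{proof}

\subsection{The ambient space in the flat norm}
We finally explain why the flat norm has to be computed in a larger space. Here $M$ need not be orientable.

\begin{proposition}\label{prop:intrinsic}
Let $X$ be as in Section \ref{sec:construction}, with $k_j=4^{jn}$ and $t_j\to0$ sufficiently fast. Then every $S\in\bI_n(X)$ satisfies $\norm{S}(\Gamma)=0$. Consequently, if $T\in\cI_n(X)$ and the flat norm modulo $2$ of $\partial T$ vanishes when computed with currents in $X$ only, then $T=0\bmod2$.
\end{proposition}

\begin{proof}
We define two Lipschitz maps $F_0,F_1\colon D_k\to\Sp^n$ that equal $*$ near $\partial D_k$. Fix a ball $V$ with closure in $(-1,1)^n\setminus[-\frac12,\frac12]^n$. Let $F_0=w_k\circ c_V$ on $V$ and $F_0=*$ elsewhere. Let $c'\colon\Sp^n\to\Sp^n$ be a $C$-Lipschitz map of degree $\pm1$ that sends the hemisphere centered at $\pi(y_0)$ to $*$. Let $F_1=c'\circ\pi$ on $D_k\cap Y$ and $F_1=*$ elsewhere. The local Lipschitz constants of $F_1$ are at most $C$. For a suitable sign, $F_0$ and $F_1$ have the same degree. By Hopf's theorem, they are then joined by a Lipschitz homotopy $H$ that equals $*$ near $\partial D_k$.

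Let $q$ be a cube of generation $j$. Transfer these maps to $D_q$ and extend them by $*$ to $X$. Since $\Sp^n$ supports no non-zero integral $(n+1)$-current, the homotopy formula gives $F_{1\#}S-F_{0\#}S=H_\#(\bb{0,1}\times\partial S)$. Hence
$$\bM(F_{0\#}S)\leq Cr_j^{-n}\norm{S}(D_q)+C_jr_j^{1-n}\norm{\partial S}(D_q),$$
where $C_j\geq1$ depends only on $D_{k_j}$.

Let $u$ be the multiplicity of the projection of $S\on(-2,2)^N$ to $(-2,2)^n$. It is a $BV$ function with $|Du|((-2,2)^n)\leq C\bM(\partial S)$. The value of $F_{0\#}S$ on the volume form is $k_jr_j^{-n}\int u\beta_q$, where $\beta_q$ is the rescaled Jacobian of $c_V$. This function is supported in $q$ and satisfies $0\leq\beta_q\leq C$ and $\int\beta_q=cr_j^n$. Therefore
$$\Big|\int u\beta_q\Big|\leq Ck_j^{-1}\norm{S}(D_q)+CC_jr_j\norm{\partial S}(D_q).$$
The Poincar\'e inequality on $\hat q$ gives
$$\int_{\hat q}|u|\leq C2^{jn}\Big(\Big|\int u\beta_q\Big|+t_j|Du|(\operatorname{int}\hat q)\Big).$$
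Summing over the cubes of generation $j$, we obtain
$$\norm{S}(\Gamma)=\int_\Gamma|u|\leq C2^{jn}\big(k_j^{-1}\bM(S)+C_jt_j\bM(\partial S)\big).$$
We choose the $t_j$ such that $2^{jn}C_jt_j\to0$. Then $\norm{S}(\Gamma)=0$.

Now let $T$ be as in the statement. For every $\epsilon>0$ we can write $\partial T=U+\partial U'+2(Q_0+\partial Q_1)$ with integer rectifiable currents in $X$ and $\bM(U')<\epsilon$. The current $T-U'-2Q_1$ is integral, so it vanishes on $\Gamma$. Letting $\epsilon\to0$, we see that $T$ has even multiplicity almost everywhere on $\Gamma$. On the other hand, $T$ is a cycle modulo $2$ in $l^\infty$, so it represents either $0$ or $[X]$. Every representative of $[X]$ has odd multiplicity on $\Gamma$, because the projection has local degree $\pm1$ there. Hence $T$ represents $0$, and $T=0\bmod2$.
\end{proof}

\end{document}
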